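# Elliptic lozenge tilings of a hexagon: arctic curve, Airy fluctuations and the barcode process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We invert the Kasteleyn matrix for a family of weights on lozenge tilings that depends on two arbitrary sequences. The family contains the elliptic weights of Borodin, Gorin and Rains and their $q$-Racah and $q$-Hahn degenerations. For all these weights and all proportions of the hexagon, we find the limit shape, the arctic curve and the bulk statistics, and we prove Airy fluctuations along the arctic curve. This settles Knizel's Tracy–Widom conjecture for the $q$-Hahn ensemble. At fixed $q$, the same formula proves convergence to the barcode process predicted by Knizel and Petrov and gives its kernel in closed form.

## 1. Introduction

Knizel [K] expressed the gap probabilities of the $q$-Hahn ensemble through a $q$-Painlevé equation. The motivation was the frozen boundary of $q^{\mathrm{volume}}$-weighted tilings of a hexagon, and the paper ends by conjecturing Tracy–Widom fluctuations there. These weights belong to the hierarchy of Borodin, Gorin and Rains [BGR]:

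$$\text{elliptic}\ \to\ q\text{-Racah}\ \to\ q\text{-Hahn}\ \to\ \text{uniform}.$$

To my knowledge, the best previous results are the following.

- **Uniform weights.** Airy statistics are known for the hexagon and for much more general polygons [BKMM, P, AH].
- **$q$-Hahn weights.** Barhoumi and Duits [BD] proved Airy statistics for the regular hexagon.
- **$q$-Racah weights, $q\to1$.** The bulk limits [BGR], the limit shape and the Gaussian global fluctuations [DK, GH, DDL] are known. These works do not treat the edge.
- **$q$-Racah weights, $q$ fixed.** Knizel and Petrov [KP] proved a law of large numbers with a new "waterfall" phase. They conjectured that its local statistics form a two-periodic determinantal process.
- **Elliptic weights.** Betea [Be] obtained a sampling algorithm and a kernel in terms of elliptic biorthogonal functions. The asymptotic analysis was left open in [BGR] and [Be], and is listed as open in [CDKL]. Even the arctic curve was unknown.

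We treat the whole hierarchy at once. The key observation is that the elliptic weights are gauge equivalent to isoradial weights in the sense of Kenyon [Ke2], in which two of the three families of train tracks carry the same parameters. For such weights the Kasteleyn matrix can be inverted by partial fractions (Theorem 3.1).

For uniform weights, our formula reduces to a form of the kernel of [P, DM]. Double integral inverses for train-track weights on other domains appear in [BdT, BBG]. The steepest descent scheme goes back to [OR].

## 2. Results

### 2.1. The model

Fix integers $A,B,C\ge1$ and put
$$N=A+B,\qquad M=A+B+C,\qquad X=\{0,\dots,A-1\}\cup\{A+C,\dots,M-1\}.$$
A *site* is a pair $(n,x)$ with $0\le n\le N$ and $0\le x<M-n$. It is drawn in row $n$, counted from the top, at abscissa $x+n/2$. A *pattern* has particles $x^n_1<\dots<x^n_{N-n}$ in row $n$, with $X$ in row $0$ and
$$x_i^{n-1}\le x_i^n<x_{i+1}^{n-1}.$$
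Unoccupied sites are *holes*.

Sites with $x+n<A$ or $x\ge A+C$ are always occupied. The remaining sites form the $A\times B\times C$ hexagon, and patterns correspond to its lozenge tilings. Particles are the lozenges bisected by a row, and holes lie on $C$ non-intersecting paths. The parameters $(N,S,T)$ of [BGR, KP] are our $(C,B,A+B)$, and their coordinates $(t,x)$ are our $(n,x+n-A)$.

Given $\alpha_1,\dots,\alpha_N$ and $\beta_0,\dots,\beta_{M-1}$, set
$$w(n,x)=(\beta_{x+n}-\beta_x)\,\frac{\prod_{x<j<x+n}(\beta_j-\alpha_n)}{\prod_{x\le j\le x+n}(\beta_j-\alpha_{n+1})}.\tag{2.1}$$
The probability of a pattern is proportional to the product of $w$ over its particles in the hexagon. Factors depending only on $n$ do not matter. Hence applying one Möbius map to all parameters does not change the measure. We allow $\alpha\equiv\infty$, which means $w=\beta_{x+n}-\beta_x$.

We use four height functions:
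$$h_{03}(n,x)=\#\{i:x^n_i\ge x\},\qquad h_{01}=N-n-h_{03},$$
$$h_{21}=\min(x,A)-h_{01},\qquad h_{23}=\min(M-n-x,B)-h_{03}.$$
They measure the distances from the stepped surface to the faces of the box. Call the holes *defects* for $h_{21}$ when $x<A$, and for $h_{23}$ when $x+n>A+C$. In all other cases the defects are the particles. Then $h_{kl}(n,x)$ is the number of defects in row $n$ of the hexagon on one side of $x$, plus a nonnegative deterministic constant.

### 2.2. Slowly varying weights

Let $L\to\infty$ with $(A,B,C)=(a,b,c)L+O(1)$, where $a,b,c>0$. The limiting hexagon is
$$\mathcal H=\{(t,s):\ 0<t<a+b,\ \ 0<s<a+c,\ \ a<s+t<a+b+c\}.$$

**Definition.** The weights are *admissible* if they are nonzero and of constant sign on each row of the hexagon, and the parameters are real with
$$\alpha_n=\alpha(n/L)+O(1/L),\qquad \beta_j=\beta(j/L)+O(1/L).$$
Here $\alpha$ and $\beta$ are real-analytic on $[0,a+b]$ and $[0,a+b+c]$ respectively, and satisfy:

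- **(A1)** $\beta$ is strictly increasing on $[a,a+c]$. Also $\beta<\beta(a)$ on $[0,a)$, and $\beta>\beta(a+c)$ on $(a+c,a+b+c]$.
- **(A2)** For some $d\in[0,a)$ we have $\alpha(r)<\min\beta$ for $r>d$. If $d>0$, then $\beta$ is increasing on $[0,a]$ and $\alpha(r)=\beta(d-r)$ for $r\le d$.

For $(t,s)\in\mathcal H$ define the following push-forwards of Lebesgue measure:
$$\nu_0=\alpha_*[t,a+b],\qquad \nu_1=\beta_*[0,s\wedge a],$$
$$\nu_2=\beta_*[s\vee a,(s+t)\wedge(a+c)],\qquad \nu_3=\beta_*[(s+t)\vee(a+c),a+b+c].$$
The signed measure $\nu=\nu_1+\nu_3-\nu_0-\nu_2$ has mass zero. Put
$$S(z)=S_{t,s}(z)=\int\log(z-r)\,d\nu(r),\qquad p_0=\alpha(t),\quad p_1=\beta(s),\quad p_2=\beta(s+t),$$
with the principal logarithm. Admissibility gives $p_0<p_1<p_2$.

The support of $\nu$ consists of four intervals $I_0\le I_1\le I_2\le I_3$. The arcs of $\mathbb R\cup\{\infty\}$ between them are the *gaps*. By Lemma 5.1, $S$ has exactly two critical points on the Riemann sphere off this support. This splits $\mathcal H$ into three sets:

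- $\mathcal L$, where they are $\omega$ and $\bar\omega$ with $\operatorname{Im}\omega>0$;
- $\mathcal F$, where they are distinct points of one gap;
- $\mathcal A$, where they coincide at a point $z_c$ of a gap.

A point of $\mathcal F\cup\mathcal A$ has *type* $kl$, with $k\in\{0,2\}$ and $l\in\{1,3\}$, if that gap lies between $I_k$ and $I_l$.

**Theorem A (limit shape, bulk and frozen regions).** Assume admissibility, and let $(n/L,x/L)\to(t,s)\in\mathcal H$.

1. We have $h_{03}(n,x)/L\to\pi^{-1}\operatorname{Im}S(\omega)$ in probability. Outside $\mathcal L$, $\omega$ is either critical point, approached from above.
2. If $(t,s)\in\mathcal L$, the tiling near $(n,x)$ converges to the ergodic translation-invariant Gibbs measure whose three lozenge densities are the harmonic measures, seen from $\omega$, of the arcs of $\mathbb R\cup\{\infty\}$ between $p_0,p_1,p_2$.
3. If $(t,s)\in\mathcal F$ has type $kl$, then for some $\varepsilon>0$, with probability at least $1-e^{-\varepsilon L}$, $h_{kl}$ vanishes within distance $\varepsilon L$ of $(n,x)$. Only one kind of lozenge then occurs there.
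4. Each row of $\mathcal H$ meets $\mathcal L$ in a nonempty open interval. The set $\mathcal A$ consists of the endpoints of these intervals that lie in $\mathcal H$, and is locally an analytic graph $s=\chi(t)$.

Let $\mathfrak A_1(\tau)>\mathfrak A_2(\tau)>\cdots$ be the stationary Airy line ensemble.

**Theorem B (edge).** Assume admissibility, and let $(t_0,s_0)\in\mathcal A$ have type $kl$. After a Möbius map we may take $z_c$ finite. Define the nonzero real numbers
$$\gamma=\Big(\frac2{S'''(z_c)}\Big)^{1/3},\quad c_1=\frac{(z_c-p_1)(z_c-p_2)}{\gamma\,(p_2-p_1)},\quad c_2=\frac{2(z_c-p_0)^2(z_c-p_1)(z_c-p_2)}{\gamma^2(p_1-p_0)(p_2-p_0)}.$$
Take integers
$$n(\tau)=Lt_0+c_2\tau L^{2/3}+O(1),\qquad x(\tau,\xi)=L\chi(n(\tau)/L)+c_1\xi L^{1/3}+O(1).$$
Then, in finite-dimensional distributions in $(\tau,\xi)\in\mathbb R^2$,
$$h_{kl}\big(n(\tau),x(\tau,\xi)\big)\ \Longrightarrow\ \#\{i:\mathfrak A_i(\tau)>\xi\}.$$
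In particular $\mathbb P(h_{kl}=0)\to F_2(\xi)$, the GUE Tracy–Widom distribution.

### 2.3. Elliptic weights

Let $\sigma$ and $\wp$ be the Weierstrass functions of a lattice $\Lambda$. In additive notation, and up to a factor depending on $n$, the elliptic weight of [BGR] is
$$\frac{\sigma(u+v)}{\sigma(u-\frac1{2L})\,\sigma(u+\frac1{2L})\,\sigma(v-\frac1{2L})\,\sigma(v+\frac1{2L})},\qquad u=u_0+\frac{x-n}L,\quad v=v_0+\frac{x+2n}L.\tag{2.2}$$
Call it *positive* if

- $\bar\Lambda=\Lambda$, and $\bar u_0\equiv u_0$, $\bar v_0\equiv v_0$ modulo $\Lambda$;
- $u=u_0+s-t$, $v=v_0+s+2t$ and $u+v$ avoid $\Lambda$ on $\overline{\mathcal H}$.

This is the interior of the positivity range considered in [Be, §2.3].

Put $\lambda=(v_0+u_0)/2$ and $\mu=(v_0-u_0)/2$. Let $\Pi(\zeta)=\sigma(\zeta)^{-8}\prod_r\sigma(\zeta+r)$, where $r$ runs over
$$-\lambda,\quad \lambda+a,\quad -\lambda-a-c,\quad \lambda+a+b+c,\quad \lambda+s,\quad -\lambda-s-t,\quad \mu+t,\quad -\mu-a-b.$$
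These eight numbers sum to zero, so $\Pi$ is elliptic. Its only pole is at $0$, of order at most $8$. Therefore
$$\Pi(\zeta)-\Pi(-\zeta)=\wp'(\zeta)\,Q_{t,s}(\wp(\zeta)),\qquad \deg Q_{t,s}\le2 .$$

**Theorem C.** Every positive elliptic weight is admissible, possibly after reflecting the hexagon. In the coordinate $\wp$, the two critical points are the roots of the quadratic $Q_{t,s}$. Thus the arctic curve is
$$\operatorname{disc}Q_{t,s}=0 .$$
The imaginary, real and trigonometric $q$-Racah weights, and the $q$-Hahn, Racah and uniform weights, are also admissible. Here $L\log q$ is fixed, and the limiting weight is assumed not to vanish on $\overline{\mathcal H}$.

### 2.4. The $q$-Hahn ensemble

This is the law on $k$-subsets of $\{0,\dots,L-1\}$ proportional to
$$\prod_{i<j}(q^{-y_i}-q^{-y_j})^2\prod_iW(y_i),\qquad W(y)=(\mathsf a\mathsf bq)^{-y}\frac{(\mathsf aq,\,q^{1-L};q)_y}{(q,\,\mathsf b^{-1}q^{1-L};q)_y}.$$

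**Corollary D.** Fix $q_0,k_0\in(0,1)$ and $\mathsf a,\mathsf b>1/q_0$. Let $q=q_0^{1/L}$, $k=k_0L+O(1)$ and $\mathsf k=q_0^{k_0}$. If
$$\mathsf a\mathsf k(\mathsf b-1)(\mathsf k-q_0)>(1-\mathsf k)(\mathsf a\mathsf k-1),\tag{2.3}$$
then there are $C_1\in(0,1)$ and $C_2>0$ such that
$$\mathbb P\big(\max_i y_i<C_1L+C_2\xi L^{1/3}\big)\to F_2(\xi).$$
If the opposite strict inequality holds, the right end is fully packed, and the same limit holds for the rightmost vacant site.

This is the conjecture in the last section of [K], together with the restriction on the parameters that it needs.

### 2.5. Fixed $q$

Fix $q\in(0,1)$ and $\kappa\in i\mathbb R\setminus\{0\}$, and put $\varkappa=|\kappa|^{-2}$. The weight of [KP] is (2.1) with
$$\alpha\equiv\infty,\qquad \beta_j=q^{j_0-j}-q^{j-j_0},\qquad q^{2j_0}=\varkappa\, q^{2A+B-1}.\tag{2.4}$$
In our coordinates the waterfall region is
$$\mathcal W=\{|b-c|<t<\min(b+c,\,2a+b-c),\quad |2s+t-2a-b|<c\}.$$
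For integers $i\ne j$ define
$$e_i=\sum_{r\in i/2+\mathbb Z}(-1)^{i/2-r}\varkappa^rq^{r^2},\qquad D=q^{1/8}(q;q)_\infty^3\sum_{r\in1/2+\mathbb Z}\varkappa^rq^{r^2/2},$$
$$\mathcal B(i,i)=\frac12+\frac{e_ie_{i+1}}{2D},\qquad \mathcal B(i,j)=\frac{q^{(j-i)/4}e_ie_{j+1}-q^{(i-j)/4}e_{i+1}e_j}{D\,(q^{(j-i)/2}-q^{(i-j)/2})}.$$
Note that $e_{i+2}=-e_i$.

**Theorem E (barcode).** Let $(t,s)\in\mathcal W$. Take integers $n_0,H$ with $n_0/L\to t$, $H/L\to s+t$ and $n_0\equiv B+C\pmod 2$. Consider the set of $i\in\mathbb Z$ such that a path steps from row $n_0+i-1$ to row $n_0+i$ along the line $x+n=H$. These are the square lozenges on a horizontal slice in [KP].

This set converges to the determinantal process with the symmetric kernel $\delta_{ij}-\mathcal B(i,j)$. The limit depends only on $q$ and $\kappa$ and has mean density $1/2$. It is invariant under even shifts and not under odd shifts.

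This proves the assertions of the barcode conjecture of [KP] about the limiting process. That paper also proposes a regularized divergent series for the kernel. Our closed form takes its place, and we do not study the series itself.

## 3. The inverse Kasteleyn matrix

In this section $X$ may be any $N$-subset of $\{0,\dots,M-1\}$, and the parameters are distinct complex numbers.

Each site is the common side of an upper and a lower triangle. Patterns correspond to perfect matchings between the upper triangles of rows $1,\dots,N$ and the lower triangles of rows $0,\dots,N-1$, with the lower triangles $(0,x)$, $x\in X$, removed. For a function $G$ on lower triangles put
$$(KG)(n,x)=(\beta_{x+n}-\beta_x)G(n,x)+(\beta_x-\alpha_n)G(n-1,x)+(\alpha_n-\beta_{x+n})G(n-1,x+1),\tag{3.1}$$
with $G=0$ on row $N$ and on the removed triangles. If $\alpha\equiv\infty$, the last two coefficients are $1$ and $-1$, and all factors $z-\alpha_i$ below are omitted.

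Multiply row $(n,x)$ of $K$ by $(-1)^x\prod_{x<j<x+n}(\beta_j-\alpha_n)$, and divide column $(n,x)$ by $(-1)^x\prod_{x\le j\le x+n}(\beta_j-\alpha_{n+1})$. The three coefficients become $w(n,x),1,1$. So $K$ is a Kasteleyn matrix for (2.1).

By [Ke1], the probability of a set of lozenges is the product of their entries in $K$ times the corresponding minor of $K^{-1}$. In particular, the particles are determinantal with kernel
$$\mathsf K(n,x;m,y)=(\beta_{x+n}-\beta_x)K^{-1}(n,x;m,y).$$

Let $P(z)=\prod_{j\in X}(z-\beta_j)$ and
$$f_{n,x}(z)=\frac{P(z)}{\prod_{j=x}^{x+n}(z-\beta_j)\prod_{i>n}(z-\alpha_i)},\qquad g_{m,y}(z)=\frac{\prod_{j=y+1}^{y+m-1}(z-\beta_j)\prod_{i>m}(z-\alpha_i)}{P(z)}.$$

**Theorem 3.1.** Write $f=f_{n,x}$ and $g=g_{m,y}$. Let $g^+$ be the sum of the principal parts of $g$ at the points $\beta_j$ with $j\ge y+m$. Then $K$ is invertible and
$$K^{-1}(n,x;m,y)=\sum_j\operatorname{Res}_{\beta_j}(fg^+)-\mathbf 1_{n<m}\sum_{j\ge y+m}\operatorname{Res}_{\beta_j}(fg).\tag{3.2}$$

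*Proof.* Fix $(m,y)$, and let $G(n,x)$ be the right side, defined at all sites.

On row $N$ the second term is absent. The function $fg^+$ is $O(z^{-2})$ and has poles only among the $\beta_j$, so $G=0$. If $n=0$ and $x\in X$, then $f$ is regular at every $\beta_j$, so the two terms cancel. Thus $G$ satisfies the boundary conditions.

The identity
$$(\beta_{x+n}-\beta_x)(z-\alpha_n)+(\beta_x-\alpha_n)(z-\beta_{x+n})+(\alpha_n-\beta_{x+n})(z-\beta_x)=0$$
says that (3.1) annihilates $(n,x)\mapsto f_{n,x}(z)$ for every $z$. Hence $(KG)(n,x)=0$ for $n\ne m$. For $n=m$ the indicator removes one of the three terms, and
$$(KG)(m,x)=(\beta_{x+m}-\beta_x)\sum_{j\ge y+m}\operatorname{Res}_{\beta_j}\frac{\prod_{i=y+1}^{y+m-1}(z-\beta_i)}{\prod_{i=x}^{x+m}(z-\beta_i)} .$$
If $x<y$, no pole is counted. If $x>y$, all poles are counted, and the residues sum to zero. If $x=y$, the only residue counted is $1/(\beta_{y+m}-\beta_y)$. So $KG=\delta_{(m,y)}$. ∎

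### Double integrals

From now until Section 9 the $\alpha_i$ are finite. Put
$$F=F_{n,x}=(z-\beta_{x+n})f_{n,x},\qquad\text{so that}\qquad 1/F=(z-\beta_x)g_{n,x}.$$
The poles of $f$ and $F$ form *group 0* (the $\alpha_i$) and *group 2* (the $\beta_j$). The poles of $g_{m,y}$ and $1/F_{m,y}$ form *group 1* (those with $j\le y$) and *group 3* (those with $j\ge y+m$). Define
$$[f,g]_{kl}=\frac1{(2\pi i)^2}\oint_{k}d\zeta\oint_{l}dz\ \frac{f(\zeta)g(z)}{z-\zeta},$$
where $\oint_k$ runs over small positive circles around the poles of group $k$.

We use this for $(f,g)=(f_{n,x},g_{m,y})$ and for $(f,g)=(F',1/F)$. In both cases $f(\infty)=0$ and $fg=O(z^{-2})$, and either $g(\infty)=0$ or $f$ has no residues. So infinity never contributes a residue. Writing $\operatorname{Res}_k$ for the sum of residues over group $k$, we get
$$[f,g]_{0l}+[f,g]_{2l}=\operatorname{Res}_l(fg),\qquad [f,g]_{k1}+[f,g]_{k3}=-\operatorname{Res}_k(fg).\tag{3.3}$$
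The first term of (3.2) equals $-\operatorname{Res}_0(fg^+)=[f,g]_{03}$.

**Lemma 3.2.** At sites of the hexagon with $0<n<N$,
$$\mathbb E\,h_{kl}=[F',1/F]_{kl}=-\frac1{(2\pi i)^2}\oint_k\oint_l\frac{F(\zeta)}{F(z)}\frac{d\zeta\,dz}{(z-\zeta)^2}.\tag{3.4}$$

*Proof.* The two integrals agree by integration by parts. Direct expansion gives
$$(\beta_{x+n}-\beta_x)(z-\zeta)f_{n,x}(\zeta)g_{n,x}(z)=\frac{F_{n,x+1}(\zeta)}{F_{n,x+1}(z)}-\frac{F_{n,x}(\zeta)}{F_{n,x}(z)}.$$
So $\sum_{x'\ge x}\mathsf K(n,x';n,x')$ telescopes. Group 3 is empty for $F_{n,M-n}$, which proves the case $kl=03$. The other cases follow from (3.3), because the residues of $F'/F$ count zeros and poles. ∎

## 4. The weights of Borodin, Gorin and Rains are admissible

Let $E$ be a Möbius transform of $\wp$. Then
$$E(z)-E(z')=\frac{\sigma(z-z')\sigma(z+z')}{e(z)e(z')}$$
for an entire function $e$. Put
$$\beta_j=E(\lambda+j/L),\qquad \alpha_n=E\big(\mu+(n-\tfrac12)/L\big).$$
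In (2.1) the factors $e(\lambda+j/L)$ cancel. The difference $\beta_{x+n}-\beta_x$ contributes $\sigma(n/L)\sigma(u+v)$, and $\beta_j-\alpha_n$ contributes
$$\sigma\big(u_0+\tfrac{j-n+1/2}L\big)\,\sigma\big(v_0+\tfrac{j+n-1/2}L\big).$$
The products over $j$ telescope and give (2.2), up to a function of $n$. For large $L$ no cancelled factor vanishes, since its argument is within $O(1/L)$ of the range of $u$ or $v$ on $\overline{\mathcal H}$.

Neighbouring weights in a row have ratio $1+O(1/L)$. It therefore remains to choose $E$ so that $\beta(r)=E(\lambda+r)$ and $\alpha(r)=E(\mu+r)$ are real and satisfy (A1) and (A2).

Adding a period to $u_0$ or $v_0$ multiplies (2.2) by a function of $n$. Reflecting the hexagon exchanges $a$ with $b$ and $(u,v)$ with $(-v,-u)$, up to shifts of size $O(1/L)$. Let $\varpi$ be the least positive real period. Modulo $\Lambda$, each of $u_0,v_0$ is real or, if $\Lambda=\varpi\mathbb Z+i\varpi'\mathbb Z$, may have imaginary part $\varpi'/2$. On $\overline{\mathcal H}$ we have the exact ranges
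$$s-t\in[-a-b,\,a+c],\qquad s+2t\in[a,\,2a+2b+c],\qquad 2s+t\in[a,\,2a+b+2c].$$

In the first two cases below take $E=1/(\wp-\wp_0)$, with $\wp_0$ slightly less than $\wp(\varpi/2)$. This function is even, nonnegative on $\mathbb R$, and increasing on $[0,\varpi/2]$. For a rectangular lattice it is negative on $\mathbb R+i\varpi'/2$.

*Neither parameter is real.* Arrange that $\operatorname{Im}v_0=-\operatorname{Im}u_0=\varpi'/2$ and $0<u+v<\varpi$. Then $2\lambda+a>0$ and $2\lambda+2a+b+2c<\varpi$, which gives (A1). Also $\alpha<0\le\beta$, which gives (A2) with $d=0$.

*Both are real.* Reflecting if necessary, arrange that $u,v>0$ and $u+v<\varpi$. Then (A1) holds as before. Moreover $u_0>a+b$ and $v_0>-a$, so $\lambda>0$ and $\beta$ increases on $[0,a+c]$. We have
$$\mu+r=\lambda-(u_0-r)=-\lambda+(v_0+r).$$
So $|\mu+r|<\lambda$ when $-v_0<r\le a+b$, while $\alpha(r)=\beta(-v_0-r)$ when $r\le-v_0$. This is (A2) with $d=\max(0,-v_0)$.

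*Exactly one is real.* Arrange that $0<v<\varpi$ and $\operatorname{Im}u_0=\varpi'/2$. Then $\operatorname{Im}\lambda=\varpi'/4$. By the half-period addition formula, $|\wp-\wp(i\varpi'/2)|$ is constant on $\lambda+\mathbb R$. So $r\mapsto\wp(\lambda+r)$ maps $\mathbb R/\varpi\mathbb Z$ injectively onto a circle.

The interval $[-v_0-a-b,\,a+b+c]$ has length less than $\varpi$. We can therefore choose $E$ so that $E(\lambda+r)$ is real, finite and increasing on it. Since $\alpha(r)=E(\lambda-v_0-r)$, both conditions hold with $d=\max(0,-v_0)$.

*Degenerate weights.* Take $\alpha\equiv\infty$ and $\beta(r)=\pm\varphi(r-r_0)$, where $\varphi(r)$ is one of
$$\sinh\theta r,\quad \cosh\theta r,\quad \cos\theta r,\quad e^{\theta r},\quad r^2,\quad r.$$
In each case $\beta(s+t)-\beta(s)$ is a function of $t$ times $\beta'(s+t/2)$. This gives the six families in Theorem C. By assumption we may choose the sign so that $\beta'>0$ on $[a/2,\,a+c+b/2]$, and (A1) follows from the same factorization. The map $z\mapsto1/(R-z)$ with $R>\max\beta$ then gives (A2).

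## 5. Critical points and contours

Let $J_k=\operatorname{supp}\nu_k$. By (A1), $J_1\le J_2\le J_3$. If $t\ge d$, then also $J_0\le J_1$, and we put $I_k=J_k$. If $t<d$, then $\nu_0$ and $\nu_1$ share the part $\beta_*[0,d-t]$. We cancel it and let $I_k$ be the supports of what remains.

In both cases
$$J_0\le I_1\quad\text{and}\quad I_0\le J_1.$$
The $I_k$ are nondegenerate, except that $I_0$ is a point when $\alpha$ is constant. Since $\alpha$ and $\beta$ are Lipschitz, $|\nu|$ dominates a multiple of Lebesgue measure on each $I_k$.

**Lemma 5.1.** The form $dS$ has exactly two zeros in $\hat{\mathbb C}\setminus\operatorname{supp}\nu$, counted with multiplicity. They are either nonreal and conjugate, or in the same gap. They avoid $\bigcup_kJ_k$.

*Proof.* Approximate $\nu$ by measures of mass zero with $m$ atoms and the same sign pattern. The corresponding forms have $m-2$ zeros. At least $m-4$ of them lie between atoms of a single $I_k$. By Hurwitz's theorem, $dS$ has at most two zeros.

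At the two ends of a gap, $S'$ tends to infinity with the same sign. So each gap contains an even number of zeros, and it suffices to find one zero.

Let $p(z)=\prod_{k=1}^3(z-\min I_k)$. Then $\tilde\nu=p\,\nu$ is a positive measure, and
$$p(z)S'(z)=\theta_1z+\theta_0+\int\frac{d\tilde\nu(r)}{z-r}$$
with $\theta_0,\theta_1$ real. If $\theta_1=0$, then $dS$ vanishes at $\infty$. If $\theta_1<0$, then $S'$ changes sign to the right of $I_3$.

If $\theta_1>0$, we use the Denjoy–Wolff theorem, as in [BB]. The map
$$z\mapsto\theta_1^{-1}\Big(\int\frac{d\tilde\nu(r)}{r-z}-\theta_0\Big)$$
preserves the upper half-plane and is bounded near $\infty$. So it has either an interior fixed point, or a real boundary fixed point $z_*$ with angular derivative
$$\theta_1^{-1}\int(r-z_*)^{-2}d\tilde\nu(r)\le1.$$
The last integral diverges at every point of $\operatorname{supp}\nu$. In either case the fixed point is off the support, and it is a zero of $S'$.

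Finally let $t<d$. We must exclude the gap between $I_0$ and $I_1$. Let $m_k$ be the mass of $|\nu|$ on $I_k$. Then
$$m_1=s\wedge a+t-d>s\wedge a+t-a\ge m_2.$$
For $z$ in this gap, the averages $\eta_k$ of $1/(z-r)$ over $I_k$ satisfy $\eta_1<\eta_2<\eta_3<\eta_0$. Hence
$$S'(z)=m_2(\eta_1-\eta_2)+(m_1-m_2)(\eta_1-\eta_0)+m_3(\eta_3-\eta_0)<0.\qquad∎$$

**End of the proof of Theorem C.** We have
$$\nu=\beta_*[0,a]+\beta_*[a+c,a+b+c]-\beta_*[s,s+t]-\alpha_*[t,a+b].$$
Integrate $\partial_\zeta\log\big(\sigma(\zeta-r)\sigma(\zeta+r)\big)$ in $r$ over these four intervals, shifted by $\lambda$ or $\mu$. This gives
$$\exp\Big(\frac d{d\zeta}S(E(\zeta))\Big)=\frac{\Pi(\zeta)}{\Pi(-\zeta)}.$$
So a zero of $dS$ of order $m$ is a root of $Q_{t,s}$ of order at least $m$. This also holds at the branch points of $\wp$, where the derivative in $\zeta$ vanishes to order $2m+1$. A root at $\wp=\infty$ means a drop in degree.

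The derivative is unbounded near the ends of $I_2$, so $Q_{t,s}\not\equiv0$. By Lemma 5.1 the critical points account for both roots.

The normalizations of Section 4 do not affect the condition $\operatorname{disc}Q_{t,s}=0$. Reflection permutes the eight shifts, and adding a period to $u_0$ or $v_0$ translates $\zeta$ by a half-period. ∎

### Conventions

By an arbitrarily small perturbation for each $L$, we may assume that all parameters are distinct and avoid the contours below.

As $(n/L,x/L)\to(t,s)$, the poles of group $k$ accumulate only on $J_k$, and no other parameters occur in $f$, $g$ or $F$. If the critical points lie in the gap through $\infty$, we use a Möbius map to move $\infty$ within that gap so that they lie to the right of $I_3$.

Let $U=\operatorname{Re}S$. Under a nonconstant analytic map, the push-forward of Lebesgue measure has a Hölder distribution function. So $U:\hat{\mathbb C}\to(-\infty,\infty]$ is continuous. It is infinite only at $I_0$, when that interval is a point. In that case "an interior point of $I_0$" below means a nearby real point.

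**Lemma 5.2.** There are piecewise smooth Jordan curves $\Gamma,\Gamma'$, symmetric about $\mathbb R$ and each meeting $\mathbb R$ twice, with the following properties.

(a) For a point of $\mathcal L$, $\Gamma$ crosses the interiors of $I_1$ and $I_3$, and $\Gamma'$ crosses those of $I_0$ and $I_2$. They pass through $\omega,\bar\omega$ in the directions of steepest descent and ascent respectively. Elsewhere $U|_\Gamma<U(\omega)<U|_{\Gamma'}$.

(b) For a point of type $kl$, let $z_k$ and $z_l$ be the critical points nearest to $I_k$ and $I_l$ along the gap. Then $\Gamma$ passes through $z_k$ and the interior of $I_{4-l}$, and $U<U(z_k)$ on $\Gamma\setminus\{z_k\}$. Likewise $\Gamma'$ passes through $z_l$ and the interior of $I_{2-k}$, and $U>U(z_l)$ on $\Gamma'\setminus\{z_l\}$. The curves bound disjoint discs on the sphere, containing $J_k$ and $J_l$ respectively.

On $\mathcal F$ we have $U(z_k)<U(z_l)$. On $\mathcal A$ the curves leave $z_c$ at angles $\pm\pi/3$ and $\pm2\pi/3$ from the direction towards $I_k$.

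*Proof.* The function $U$ is superharmonic off $I_1\cup I_3$ and subharmonic off $I_0\cup I_2$. Let $z_*$ be a critical point. By the maximum principle, every component of $\{U<U(z_*)\}$ meets $I_1\cup I_3$, and every component of $\{U>U(z_*)\}$ meets $I_0\cup I_2$.

These sets are open and symmetric. So a short descending segment from $z_*$ extends, within the upper half-plane and the sublevel set, to a simple arc ending in the interior of $I_1$ or $I_3$. Ascending segments extend in the same way to $I_0$ or $I_2$.

(a) Two descending and two ascending arcs leave $\omega$ in alternating order. If the descending arcs met, they would enclose an ascending arc, which could not then reach $\mathbb R$. The same holds with the roles exchanged. So the four arcs are disjoint and their endpoints alternate. Hence each $I_k$ contains one endpoint.

(b) Near both ends of the gap, $U$ increases in the direction from $I_l$ to $I_k$. On $\mathcal F$, therefore, $z_l$ is a local maximum along $\mathbb R$ and $z_k$ is a lower local minimum. Start a descending arc vertically from $z_k$ and an ascending arc vertically from $z_l$. On $\mathcal A$, start them at the angles $\pi/3$ and $2\pi/3$.

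The two arcs are disjoint, and the cyclic order is
$$z_l,\ z_k,\ I_k,\ I_{4-l},\ I_{2-k},\ I_l.$$
So the descending arc ends before the ascending one in this order. This forces the stated endpoints.

In both cases, reflect the arcs in $\mathbb R$ to close the curves. ∎

We need two estimates, valid as $(n/L,x/L)\to(t,s)$. Riemann sums give
$$F'/F=L\,S'_{n/L,x/L}+O(1)\quad\text{locally uniformly off }\textstyle\bigcup_kJ_k.\tag{5.1}$$
We also have, uniformly,
$$\tfrac1L\log|F|\le U+o(1)\ \text{ near }\Gamma,\qquad \tfrac1L\log|F|\ge U-o(1)\ \text{ near }\Gamma'.\tag{5.2}$$
Indeed, the poles of $F$ stay away from $\Gamma$. For its zeros, bound $\log|z-r|$ by $\log\max(|z-r|,\varepsilon)$, let $L\to\infty$, and then let $\varepsilon\to0$ using Dini's theorem. The bound near $\Gamma'$ is symmetric.

The upper bound also holds for $f$, and for $F'$ by Cauchy's estimate. The lower bound also holds for $1/g$.

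## 6. The liquid and frozen regions

**Frozen points.** Deform the contours in (3.4) to $\Gamma$ and $\Gamma'$. By (5.2),
$$\mathbb E h_{kl}\le\exp\big(L(U(z_k)-U(z_l)+o(1))\big).$$
This holds along every sequence tending to $(t,s)$, so an exponential bound holds uniformly in a neighbourhood. Since $h_{kl}$ is a nonnegative integer, a union bound proves Theorem A(3).

**Liquid points.** Orient $\Gamma$ and $\Gamma'$ counterclockwise. Let $\mathcal D$ be the integral defining $[f,g]$, taken over $\Gamma\times\Gamma'$. It converges absolutely, because the curves cross transversally.

Let $f_2$ be the sum of the principal parts of $f$ at group 2. The $\zeta$-integral equals $f_2(z)$ outside $\Gamma$ and $f_2(z)-f(z)$ inside. If $\Gamma'$ crosses $I_2$ at $r$, then
$$\mathcal D=[f,g]_{21}+\sum_{\text{group 2, left of }r}\operatorname{Res}(fg)-\frac1{2\pi i}\int_{\bar\omega\to r\to\omega}fg\,dz.$$
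By (3.3), $[f,g]_{03}=[f,g]_{21}+\operatorname{Res}_2(fg)+\operatorname{Res}_3(fg)$. Hence
$$[f,g]_{03}=\mathcal D+\frac1{2\pi i}\int_{\bar\omega}^{\omega}fg\,dz,\tag{6.1}$$
where the path passes to the right of all poles.

Move the crossing points slightly, to the critical points $\omega_L,\bar\omega_L$ of $S_{n/L,x/L}$. Let $\operatorname{dist}$ denote the distance to this pair. For two sites at bounded distance, and also for $(f,g)=(F'/L,1/F)$, the estimates (5.1) and (5.2) give
$$f(\zeta)g(z)=O\big(e^{-\varepsilon L(\operatorname{dist}(\zeta)^2+\operatorname{dist}(z)^2)}\big)\quad\text{on }\Gamma\times\Gamma'.$$
So $\mathcal D=O(L^{-1/2})$. For the second pair, (6.1) yields
$$\mathbb Eh_{03}/L\to\pi^{-1}\operatorname{Im}S(\omega).\tag{6.2}$$

For the first pair, with the usual convention for reversed products,
$$fg=\prod_{i=m+1}^n(z-\alpha_i)\ \prod_{j=y+1}^{x-1}(z-\beta_j)\Big/\prod_{j=y+m}^{x+n}(z-\beta_j).\tag{6.3}$$
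The three clusters of factors converge to $p_0,p_1,p_2$. The second sum in (3.2) collects the residues near $p_2$. Therefore
$$K^{-1}(n,x;m,y)\to\frac1{2\pi i}\int_{\bar\omega}^\omega\Big(\frac{z-p_0}{z-p_2}\Big)^{n-m}\Big(\frac{z-p_1}{z-p_2}\Big)^{x-y}\frac{dz}{(z-p_1)(z-p_2)}.$$
The path crosses $(p_2,\infty)$ if $n\ge m$, and $(p_1,p_2)$ otherwise.

Apply the Möbius map sending $p_0,p_1,p_2$ to $1,0,\infty$, and let $\Omega$ be the image of $\bar\omega$. Up to conjugation, the limit of $\mathsf K$ becomes
$$\frac1{2\pi i}\int_{\bar\Omega}^{\Omega}(1-z)^{n-m}z^{x-y-1}dz .$$
This is the incomplete beta kernel of the ergodic Gibbs measure [OR, P]. Its lozenge densities are the angles of the triangle $0,1,\Omega$ divided by $\pi$, which are the stated harmonic measures. This proves Theorem A(2).

## 7. The edge: proof of Theorem B

**Step 1: local geometry.** Near $(t_0,s_0,z_c)$ the function $S'$ is jointly analytic, with
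$$\partial_sS'=\frac1{z-p_1}-\frac1{z-p_2}\ne0,\qquad \partial_tS'=\frac1{z-p_0}-\frac1{z-p_2}.$$
By Lemma 5.1, $S'''(z_c)\ne0$. So the equations $S'=S''=0$ have a unique local analytic solution $s=\chi(t)$, $z=z_c(t)$. The double zero splits into a nonreal pair on one side of this curve and a real pair on the other.

At $(t_0,s_0)$ put $T=\partial_tS+\chi'\partial_sS$. Then $T'(z_c)=0$, and $T'$ has residues $(\rho_0,\rho_1,\rho_2)=(1,\chi',-1-\chi')$ at $p_0,p_1,p_2$. Hence
$$T'(z)=\frac{(p_0-p_1)(p_0-p_2)}{p_0-z_c}\cdot\frac{z-z_c}{(z-p_0)(z-p_1)(z-p_2)}.$$
In particular all $\rho_i$ are nonzero, and $z_c$ is the only critical point of $T$.

The constants of Theorem B satisfy $\gamma c_1\partial_sS'(z_c)=-1$ and $\gamma^2c_2T''(z_c)=-2$. Differentiating $S''=0$ along the curve gives $z_c'(t_0)=\gamma/c_2$.

Put
$$z=z_c+\gamma L^{-1/3}Z,\qquad \Phi_{\tau,\xi}(Z)=\tfrac13(Z-\tau)^3-\xi(Z-\tau).$$
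By (5.1) and Taylor's formula, $\partial_Z\log F_{n,x}\to(Z-\tau)^2-\xi$. So for suitable constants $C_{n,x}$,
$$F_{n,x}(z)/C_{n,x}\to e^{\Phi_{\tau,\xi}(Z)}\tag{7.1}$$
locally uniformly in $Z$ and $\xi$. For $|z-z_c|\le\varepsilon$ we also have
$$\log(F_{n,x}/C_{n,x})=Z^3/3+O(\varepsilon|Z|^3+|Z|^2+1).\tag{7.2}$$

**Step 2: decomposition.** Let $(m,y)$ correspond to $(\tau',\xi')$, and write $\Phi=\Phi_{\tau,\xi}$ and $\tilde\Phi=\Phi_{\tau',\xi'}$. The constant $\gamma$ is positive for the types $03$ and $21$, and negative for the other two. In the $Z$-plane, $I_k$ is always on the right. In all four cases (3.2) and (3.3) give
$$K^{-1}=\operatorname{sgn}(\gamma)\,[f,g]_{kl}+\Sigma,\qquad \Sigma=\sum_{p_i>z_c}R_i-\mathbf 1_{n<m}R_2 .\tag{7.3}$$
Here $R_i$ is the sum of the residues of (6.3) near $p_i$, so $R_0+R_1+R_2=0$.

Let $\delta=\operatorname{sgn}(\gamma c_1)$, so that $\delta=-1$ exactly when $p_1<z_c<p_2$. This happens for type $21$ with $s_0<a$ and for type $23$ with $s_0+t_0>a+c$. These are exactly the cases where the defects are holes.

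With $\zeta=z_c+\gamma L^{-1/3}W$, (7.1) gives
$$\frac{C_{m,y}}{C_{n,x}}(\beta_{x+n}-\beta_x)f(\zeta)g(z)\to\frac1{\gamma c_1}e^{\Phi(W)-\tilde\Phi(Z)}.\tag{7.4}$$

**Step 3: the double integral.** Use the contours of Lemma 5.2(b), with their vertices moved to $W=1$ and $Z=-1$. Outside a small fixed disc around $z_c$ the contribution is exponentially small, by (5.2). Inside it, (7.2) gives a cubic exponential majorant.

So we may pass to the limit under the integral. The limiting $W$-contour has asymptotic directions $e^{\pm i\pi/3}$ and is traversed downward. The limiting $Z$-contour has directions $e^{\pm2i\pi/3}$ and is traversed upward.

**Step 4: the term $\Sigma$.** Suppose $\tau=\tau'$, so $n=m$. If $x\ne y$, then (6.3) has poles in only one cluster, so $\Sigma=0$. If $x=y$, then $(\beta_{x+n}-\beta_x)\Sigma=\mathbf 1_{\delta=-1}$.

Suppose $\tau\ne\tau'$. The $i$th cluster in (6.3) lies within $O(L^{-1/3})$ of $p_i$ and has degree $(n-m)\rho_i+O(L^{1/3})$. Two of the $p_i$ are adjacent to $z_c$ on the circle $\mathbb R\cup\{\infty\}$. Call the third one $p_*$.

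The sign of $(n-m)T''(z_c)$ is that of $\tau'-\tau$, and $T$ has no other critical point. If $\tau>\tau'$, the two adjacent clusters therefore consist of zeros. Only one cluster has poles, so all $R_i$ vanish and $\Sigma=0$.

If $\tau<\tau'$, the adjacent clusters consist of poles and the cluster at $p_*$ consists of zeros. There are three cases.

- If $p_0<z_c<p_1$, then $R_2=0$ and $\Sigma=R_1$.
- If $p_1<z_c<p_2$, then $n>m$ and $\Sigma=R_2$.
- If $z_c>p_2$, then $n<m$, $R_1=0$ and $\Sigma=-R_2$.

In each case
$$\Sigma=-\frac1{2\pi i}\int_{\mathcal C}fg\,dz,$$
where $\mathcal C$ is the circle with diameter $[z_c,p_*]$, oriented upward at $z_c$.

The function $(n-m)\operatorname{Re}T$ strictly decreases along $\mathcal C$ away from $z_c$. To see this, send $p_*$ to $\infty$. Then $\mathcal C$ becomes a vertical line, and the function becomes a negative combination of logarithms of distances to two real points.

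Away from the $p_i$ we have $(fg)'/(fg)=(n-m)T'+O(L^{1/3})$, and near $p_*$ there are only zeros. So on $\mathcal C$,
$$|fg(z)/fg(z_c)|\le e^{-\varepsilon|Z|^2+O(|Z|)}.$$
We may again pass to the limit using (7.4).

**Step 5: conclusion.** The defects have kernel $\mathsf K$ if $\delta=1$ and $\mathrm{Id}-\mathsf K$ if $\delta=-1$. Multiply this kernel by $|c_1|L^{1/3}C_{m,y}/C_{n,x}$. By Steps 2–4 it converges, locally uniformly in $\xi,\xi'$, to
$$\frac1{(2\pi i)^2}\iint\frac{e^{\Phi(W)-\tilde\Phi(Z)}}{W-Z}\,dW\,dZ-\frac{\mathbf 1_{\tau<\tau'}}{2\pi i}\int_{i\mathbb R}e^{\Phi(Z)-\tilde\Phi(Z)}dZ,$$
where all contours now go upward. Inserting $(W-Z)^{-1}=\int_0^\infty e^{-r(W-Z)}dr$ and evaluating the Gaussian integral identifies this with
$$\Big(\int_0^\infty-\ \mathbf 1_{\tau<\tau'}\int_{-\infty}^\infty\Big)e^{-r(\tau-\tau')}\operatorname{Ai}(\xi+r)\operatorname{Ai}(\xi'+r)\,dr .$$
This is the extended Airy kernel. So the numbers of defects in bounded $\xi$-intervals, at finitely many times, converge jointly to the Airy counts.

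Step 3 applies equally to (3.4) and gives
$$\mathbb E\,h_{kl}\big(n(\tau),x(\tau,\xi)\big)\to\int_0^\infty r\operatorname{Ai}(\xi+r)^2\,dr .\tag{7.5}$$
The limit decreases to $0$ as $\xi\to\infty$. Hence, for $\xi<\xi'$, the value of $h_{kl}$ at $\xi$ is the number of defects between $\xi$ and $\xi'$ plus its value at $\xi'$. The latter is a nonnegative integer whose mean is arbitrarily small for large $\xi'$. Letting $L\to\infty$ and then $\xi'\to\infty$ proves Theorem B. ∎

## 8. Completion of Theorem A, and the $q$-Hahn ensemble

**Proof of Theorem A(1).** On $\mathcal L$ the mean converges by (6.2). On $\mathcal F\cup\mathcal A$ we have $\mathbb Eh_{kl}=o(L)$, by Section 6, (7.5) and the Lipschitz property of heights. For the types $03,23,21,01$, this says that $\mathbb Eh_{03}/L$ tends respectively to
$$0,\qquad |\nu_3|,\qquad |\nu_0|-|\nu_1|,\qquad |\nu_0|,$$
where $|\nu_k|$ is the total mass. In each case the limit is $\nu((\omega,\infty))=\pi^{-1}\operatorname{Im}S(\omega)$.

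Concentration follows from the martingale argument of [CEP]. The weight of a pattern is the exponential of a linear functional of its heights. So the conditional laws are monotone in the prescribed heights and commute with adding a constant. Revealing the heights along row $n$ one at a time gives a martingale with $O(L)$ increments, each at most $1$ in size. Azuma's inequality applies. ∎

**Proof of Theorem A(4).** The sets $\mathcal L$ and $\mathcal F$ are open. By Step 1 of Section 7, each point of $\mathcal A$ has $\mathcal L$ on one side of it in its row and $\mathcal F$ on the other.

At a point outside $\mathcal L$ we have $\mathbb Eh_{kl}=o(L)$. So the defects have density zero on one whole side of that point, and by A(2) there is no liquid point on that side. Hence $\mathcal L$ meets each row in an interval.

If this interval were empty, the row would lie in $\mathcal F$, and the particle density would be identically $0$ or $1$. But the row of the hexagon contains order $L$ particles and order $L$ holes. ∎

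**Proof of Corollary D.** Take $\alpha\equiv\infty$ and $\beta(r)=q_0^{-r}$. By [BGR, Theorem 4.1], for $n<\min(A,B)$ the holes of row $n$, in the coordinate $y=x+n-A$, form the $q$-Hahn ensemble with
$$k=C,\qquad L=n+C,\qquad \mathsf a=q^{-B-C},\qquad \mathsf b=q^{-A-C}.$$
Define $c=k_0$ and $t=1-k_0$, and define $a,b$ by $\mathsf a=q_0^{-b-c}$ and $\mathsf b=q_0^{-a-c}$. Then $t<\min(a,b)$. First consider any integers $A=aL+O(1)$ and $B=bL+O(1)$.

As $s\uparrow a+c$, the interval $I_2$ shrinks to $z_*=\beta(a+c)$. Direct integration gives
$$z_*S'_{t,a+c}(z_*)=\frac1{\log(1/q_0)}\log\frac{(q_0^{-a-c}-1)(1-q_0^{t})}{(q_0^{-c}-1)(1-q_0^{b})}.$$
This is positive exactly when (2.3) holds.

In that case, for $s$ close to $a+c$, $S'$ is positive at a fixed point slightly to the right of $z_*$. It tends to $-\infty$ at the right end of $I_2$. So $(t,s)\in\mathcal F$, with type $23$ and $s+t>a+c$.

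As $s$ decreases, the type persists up to the right endpoint of the liquid interval. So does the inequality $s+t>a+c$, because the gap closes at equality. There $h_{23}$ counts the holes at or to the right of $x$, and Theorem B gives the claim.

Under the opposite inequality the same argument gives type $21$ with $s>a$. The defects are then the vacant sites of the ensemble.

It remains to treat exponents that are not integers. The ratio
$$\frac{W(y+1)}{W(y)}=\frac{(q^{y+1}-\mathsf a^{-1})(q^{y+1-L}-1)}{q(1-q^{y+1})(\mathsf b-q^{y+1-L})}$$
increases with $\mathsf a$ and decreases with $\mathsf b$. The ensemble is log-supermodular on the lattice of increasing $k$-tuples. By the FKG inequality it is stochastically monotone in each parameter. It is therefore sandwiched between two ensembles with integer $A$ and $B$ as above, and these have the same limit. ∎

## 9. The barcode: proof of Theorem E

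We use (2.4). Put $n=n_0+i$ and $m=n_0+j$, with $i,j$ fixed. The lozenge in question joins the lower triangle $(n-1,H-n+1)$ to the upper triangle $(n,H-n)$, and its entry in $K$ is $-1$. So the process has kernel $-K^{-1}(n-1,H-n+1;\,m,H-m)$. In (3.2) we now have
$$f=P\Big/\prod_{l=H-n+1}^{H}(z-\beta_l),\qquad g=\prod_{l=H-m+1}^{H-1}(z-\beta_l)\Big/P.$$

**Step 1: the scale.** Define $k_\pm$ by
$$k_++k_-=2A+B-1,\qquad k_+-k_-=n_0+C+1.$$
They are integers by the parity assumption. Exactly $n_0$ points of $X$ lie strictly between them.

The inequalities defining $\mathcal W$ say three things, each with a margin of order $L$:

- $k_-$ lies inside the left block of $X$;
- $k_+$ lies inside the right block of $X$;
- $Y=[H-n_0+1,H]$ lies inside $(k_-,k_+)$.

Let $r_*=k_+-j_0$ and $\rho=q^{-r_*}$. For fixed $l\in\mathbb Z$,
$$\beta_{k_+-l}/\rho\to q^l,\qquad \beta_{k_-+l}/\rho\to-q^l/\varkappa.$$
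On $Y$, the ratios $\beta_l/\rho$ are exponentially small. Put
$$\vartheta(z)=(q,z,q/z;q)_\infty=\sum_{l\in\mathbb Z}(-1)^lq^{l(l-1)/2}z^l,\qquad\Theta(z)=\vartheta(z)\vartheta(-\varkappa z).$$
Then there are constants $C_L$ such that, locally uniformly on $\mathbb C\setminus\{0\}$,
$$\rho^{i}f(\rho z)/C_L\to z^{-i}\Theta(z),\qquad \rho^{j-1}/(C_L\,g(\rho z))\to z^{1-j}\Theta(z).\tag{9.1}$$

The second term of (3.2) equals $-\mathbf 1_{i\le j}\prod_{l=H-m+1}^{H-n}(\beta_H-\beta_l)$. After multiplication by $\rho^{i-j}$ it tends to $-\delta_{ij}$. The first term equals
$$\sum_{k\in X,\ k\ge H}\operatorname{Res}_{\beta_k}g\cdot\frac1{2\pi\mathrm i}\oint_{|\zeta|=\rho\sqrt q}\frac{f(\zeta)\,d\zeta}{\zeta-\beta_k}.\tag{9.2}$$
This circle encloses all poles of the integrand, because $f(\beta_k)=0$ for $k\in X$ with $k>H$.

**Step 2: domination.** We have the exact formula
$$|\beta_k-\beta_l|=q^{-\max(|k-j_0|,|l-j_0|)}(1-q^{|k-l|})(1+q^{|k+l-2j_0|}).$$
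The product of the last two factors over any set of $l\ne k$ is bounded above and below by positive constants. Put
$$\Psi(r)=\sum_{l\in X}\max(r,|l-j_0|)-\sum_{l\in Y}\max(r,|l-j_0|).$$
Then $|C_L|\asymp q^{-\Psi(r_*)}$. With $r=|k-j_0|$, the $k$th term of (9.2) times $\rho^{i-j}$ is
$$O\big(q^{\Psi(r)-\Psi(r_*)-O(|r-r_*|)}\big).$$

Let $V_r=[j_0-r,j_0+r]$, so that $\Psi'(r)=\#(X\cap V_r)-\#(Y\cap V_r)$. For $|r-r_*|\le\varepsilon L$ this equals $2(r-r_*)+O(1)$. For $r\ge r_*$ it is nondecreasing.

For $r\le r_*$ we claim that $\Psi'(r)\le O(1)$. Indeed,
$$\Psi'(r)=2r-|V_r\cap[A,A+C]|-|V_r\cap Y|+O(1).$$
The intervals $[A,A+C]$ and $Y$ lie in $V_{r_*}$, and their lengths sum to $2r_*+O(1)$. Sliding them to opposite ends of $V_{r_*}$ does not increase their intersections with $V_r$. After sliding they cover $V_{r_*}$ up to $O(1)$, which proves the claim.

Since $|r-r_*|=O(L)$, it follows that
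$$\Psi(r)-\Psi(r_*)\ge\varepsilon'(r-r_*)^2-O(|r-r_*|).$$
So dominated convergence applies to (9.2). Indices near $k_-$ do not occur, because $k\ge H$. By (9.1), the conjugated kernel converges to $\delta_{ij}-\mathcal G(i,j)$, where
$$\mathcal G(i,j)=\sum_{z\in q^{\mathbb Z}}\frac{z^{j-1}}{\Theta'(z)}\cdot\frac1{2\pi\mathrm i}\oint\frac{\zeta^{-i}\Theta(\zeta)}{\zeta-z}\,d\zeta .$$
The integral is over any circle centred at $0$.

**Step 3: evaluation.** Let $\gamma_l=\varkappa^{l/2}q^{l(l-2)/4}$. Multiplying the two series shows that the coefficient of $z^l$ in $\Theta$ is $\gamma_le_l$. We also have
$$\Theta(qz)=-\frac{\Theta(z)}{\varkappa z^2},\qquad \Theta'(1)=-(q;q)_\infty^3\,\vartheta(-\varkappa).$$
Hence
$$\sum_{z\in q^{\mathbb Z}}\frac{z^{l-1}}{\Theta'(z)}=\frac1{\Theta'(1)}\sum_{k\in\mathbb Z}(-\varkappa)^kq^{k^2+k(l-1)}=\frac{e_{l+1}}{D\gamma_l}.$$
Subtracting the integrands, and separately substituting $(\zeta,z)\mapsto(q\zeta,qz)$, gives
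$$\mathcal G(i,j)-\mathcal G(i+1,j+1)=\frac{\gamma_i}{\gamma_j}\frac{e_ie_{j+1}}D,\qquad \mathcal G(i+2,j+2)=q^{i-j}\mathcal G(i,j).\tag{9.3}$$
For $i\ne j$, apply the first relation twice and then the second. This yields
$$\mathcal G(i,j)=\frac{\gamma_i}{\gamma_j}\,\frac{e_ie_{j+1}-q^{(i-j)/2}e_{i+1}e_j}{D(1-q^{i-j})}=\frac{\gamma_iq^{-i/4}}{\gamma_jq^{-j/4}}\,\mathcal B(i,j).$$
The prefactor is a conjugation and does not affect the process.

For the diagonal, let $\mathcal G^-$ be the same sum taken over the negative zeros of $\Theta$. Apply the residue theorem in $z$ inside and outside the $\zeta$-circle. This is allowed because $1/\Theta$ decays faster than any power along suitable circles tending to $0$ and to $\infty$. The Cauchy integral jumps by $z^{-i}\Theta(z)$ across the circle, so
$$\mathcal G(i,i)+\mathcal G^-(i,i)=1.$$

The involution $z\mapsto-q/(\varkappa z)$ preserves $\Theta$ and exchanges its two families of zeros. Applying it to both variables gives $\mathcal G^-(i,i)=\mathcal G(1-i,1-i)$. So $\mathcal G(0,0)+\mathcal G(1,1)=1$. Together with (9.3), this gives $\mathcal G(i,i)=\mathcal B(i,i)$.

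The formula for $\mathcal B$ shows symmetry, two-periodicity and mean density $1/2$. Invariance under an odd shift would require $\mathcal B(0,0)=\mathcal B(1,1)$ and $\mathcal B(0,1)^2=\mathcal B(1,2)^2$. These say that $e_0e_1=0$ and $e_0^2=e_1^2$. Then $\Theta\equiv0$, which is false. ∎
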